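\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\LI}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Gd}{\check{G}}
\newcommand{\Bd}{\check{B}}
\newcommand{\Td}{\check{T}}
\newcommand{\gd}{\check{\mathfrak{g}}}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cont}{ct}
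\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{Hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\title[$\LI$-invariants for groups with discrete series]{Automorphic and Fontaine--Mazur L-invariants for groups with discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F80; Secondary 11F55, 11F75, 11F85}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of a semi-simple group $G$ that is cohomological for the trivial coefficient system and Steinberg at a prime $\p$.
Gehrmann conjectured that the automorphic $\LI$-invariants of $\pi$ have codimension one, are independent of all choices and agree with the Fontaine--Mazur $\LI$-invariants of the associated Galois representation.
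We prove this for symplectic, odd orthogonal and unitary groups of arbitrary rank and signature over totally real fields.
No assumption is made on the residual Galois representation, on the multiplicity of $\pi$ or on the geometry of the eigenvariety.
For an arbitrary group with discrete series we deduce the conjectures from Langlands reciprocity for classical automorphic representations.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $f$ be a newform of weight two that is Steinberg at $p$.
Its $\LI$-invariant can be read off from the restriction of its Galois representation to a decomposition group at $p$.
Following Teitelbaum \cite{Te} and Darmon \cite{Da}, it can also be read off from the cohomology of a $p$-arithmetic group.
That both recipes give the same number is the link between the exceptional zero formula and local arithmetic, and it is what allows Stark--Heegner points to be defined on the correct elliptic curve.

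Gehrmann \cite{Ge} extended the second recipe to every semi-simple group $G$ over a number field $F$ that is split at a prime $\p\mid p$.
Let $\pi$ be a suitable cuspidal representation of $G$ with $\pi_\p$ the Steinberg representation, and let $\Omega$ be a $p$-adic coefficient field.
To a simple root $i$, a sign character $\epsilon$ and a cohomological degree he attaches a subspace of $\Hom_{\cont}(F_\p^\times,\Omega)$.
In this article $G_\infty$ has discrete series.
Then only one degree occurs, and we denote the subspace by $\LI_i(\pi,\p)^\epsilon$.
The conjectures in Sections 3.3 and 5.1 of \cite{Ge} predict the following:
\begin{enumerate}[(I)]
\item $\LI_i(\pi,\p)^\epsilon$ has codimension one and does not depend on $\epsilon$.
\item The local Galois representation $\rho_{\pi,\p}$ is special, and its Fontaine--Mazur $\LI$-invariant $\LI_i(\rho_{\pi,\p})$ is this subspace.
\end{enumerate}
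The closest earlier results are these:
\begin{itemize}
\item Gehrmann proves (II) for definite unitary groups, under restrictions on the level and the residual representation, using a theorem of Ding \cite{Di}.
\item Gehrmann and Rosso \cite{GR} express automorphic $\LI$-invariants as derivatives of Hecke eigenvalues when the eigenvariety is \'etale over weight space at $\pi$.
They deduce the conjectures for Hilbert modular forms and, under mild assumptions, for definite unitary groups.
\item Barrera Salazar, Graham and Williams \cite{BGW1,BGW2} obtain conditional results for $GL_n$ over $\Q$, which has no discrete series for $n\geq3$.
\end{itemize}
We prove the following two theorems (see Theorems \ref{classical} and \ref{main}).
In both, $G$ and $\pi$ satisfy the standing assumptions of \cite{Ge}, which we recall in Section \ref{Setup}.

\begin{ThmA}
Let $F$ be totally real and let $G$ be the quotient by a central subgroup of one of the following groups:
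\begin{itemize}
\item $Sp_{2n}$, or an inner form of it that is split at all finite places,
\item the special orthogonal group of a quadratic space of odd dimension,
\item the unitary group of a hermitian space over a CM extension of $F$.
\end{itemize}
Then {\rm (I)} and {\rm (II)} hold for every $\pi$.
\end{ThmA}

\begin{ThmB}
Let $G$ be any semi-simple group such that $G_\infty$ has discrete series.
Suppose that discrete cohomological automorphic representations of $G$ have Galois representations satisfying the usual local-global compatibility; more precisely, assume Hypothesis {\rm (R)} of Section \ref{Reciprocity}.
Then {\rm (I)} and {\rm (II)} hold.
\end{ThmB}

Theorem A covers Hilbert--Siegel modular forms of every genus, and also groups like $SO(2n,1)$, $n\geq 2$, that have no Shimura variety.
It implies that the $\LI$-invariants of different inner forms agree, which is the higher rank version of the equality of the invariants of Darmon and Teitelbaum (Corollary \ref{inner}).
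For the remaining groups, among them the even orthogonal and the exceptional ones, our result is conditional.
We prove nothing about groups without discrete series.

Let us describe the argument.
As in \cite{GS} and \cite{GR} we differentiate along a Hida family.
Two difficulties arise.
First, all members of an archimedean $L$-packet can contribute to the same cohomology group.
So the $\pi$-isotypic component is rarely a line, several families might cross at $\pi$, and the derivative of a Hecke operator at $\p$ is a matrix.
One has to show that this matrix is scalar, and studying the families one at a time only determines its eigenvalues.
Second, a homomorphism to a general reductive group is not determined by the conjugacy classes of its values.
So there is no a priori reason for the Galois representations of classical points to vary analytically with the Hecke eigenvalues.

The Steinberg component resolves both problems.
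It forces the Zariski closure of the image of $\rho_\pi$ to contain a regular unipotent element.
In Section \ref{Dual} we show that, near such a representation, all matrix coefficients are given by uniformly convergent power series in finitely many spherical Hecke eigenvalues.
We then substitute the Hecke operators themselves into these series.
This yields cocycles with values in matrices, which converge to a scalar cocycle, and the relation of Greenberg--Stevens and Colmez \cite{GS,Co} follows entry by entry.
Sections \ref{Local} and \ref{Families} connect Hida families with $\p$-arithmetic cohomology without any assumption on the Hecke algebra.

\subsection*{Notations}
We fix an isomorphism $\Qpb\cong\C$ and a finite extension $\Omega\subseteq\Qpb$ of $\Q_p$ with ring of integers $R$.
We enlarge $\Omega$ when necessary.
In particular, it contains all conjugates of $F_\p$ and all square roots of elements of $\Q_p$.
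We write $\Gal_K$ for the absolute Galois group of a field $K$ and $\omega$ for the cyclotomic character.
Frobenius elements are arithmetic, and they correspond to uniformizers under class field theory.
In this way unitary characters of $F_\p^\times$ are viewed as characters of $\Gal_{F_\p}$, and $\Hom_{\cont}(F_\p^\times,\Omega)=\HH^1(\Gal_{F_\p},\Omega)$.

\section{The setup}\label{Setup}
We keep the assumptions of \cite[Section 1]{Ge}.
Thus $G$ is a connected semi-simple group over $F$ that is split over $F_\p$.
The prime $p$ is odd if $G$ has a factor of type $B$, $C$ or $F_4$, and $p>3$ if it has a factor of type $G_2$.
The representation $\pi$ is cuspidal, cohomological for the trivial coefficient system and tempered at infinity, and $\pi_\p$ is the Steinberg representation of $G_\p=G(F_\p)$.
We use the strong multiplicity one hypothesis in the same form as \cite{Ge} does.

\begin{Hyp}[SMO]
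Let $\pi'$ be an automorphic representation with $\pi'^{\p,\infty}\cong\pi^{\p,\infty}$ that has Iwahori-fixed vectors at $\p$ and non-zero $(\mathfrak g,K_\infty^\circ)$-cohomology.
Then $\pi'$ occurs only in the cuspidal spectrum, $\pi'_\p$ is Steinberg and $\pi'_\infty$ is tempered.
\end{Hyp}

Here $K_\infty\subseteq G_\infty$ is a maximal compact subgroup.
Throughout we assume that
$$\rk G_\infty=\rk K_\infty,$$
and we put $q=\frac12\dim G_\infty/K_\infty$.

Fix a split model of $G_{F_\p}$ over $\OO_\p$ and a Borel subgroup $B=TN$ with set of simple roots $\Delta$.
We identify these groups with their $F_\p$-points and write $B_0=T_0N_0$ for their $\OO_\p$-points.
For $n\geq1$ let $I_n\subseteq G(\OO_\p)$ be the preimage of $B(\OO_\p/\p^n)$, and put $I=I_1$.

Fix a character $\epsilon\colon\pi_0(G_\infty)\to\{\pm1\}$ and a compact open subgroup $K^\p\subseteq G(\A^{\p,\infty})$ with $(\pi^{\p,\infty})^{K^\p}\neq0$.
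Let $S$ be a finite set of places, containing those above $p\infty$, outside of which $K^\p$ is a product of hyperspecial subgroups.
Let $\T$ be the spherical Hecke algebra away from $S$ over $R$.
It acts on $\pi$ through a character $\varphi\colon\T\to R$.

For a representation $V$ of $G_\p$ put
$$\HH^d(V)=\HH^d\big(G(F),\ \mathrm{Maps}(G(\A^{\p,\infty})/K^\p,V'(\epsilon))\big).$$
Here $V'$ is the algebraic dual if $V$ is smooth over $\Omega$, the continuous dual if $V$ is a Banach or locally analytic representation, and $\Hom_R(V,\Omega/R)$ if $V$ is a smooth torsion module.
Let $\HH^d_c(V)\to\HH^d(V)$ be the variant with compact support from \cite[Section 3.6]{Ge}, graded so that this map preserves degrees.
Both are contravariant $\delta$-functors with an action of the Hecke algebra of level $K^\p$.
We use three standard properties.
\begin{itemize}
\item If $V=\cind_{K_\p}^{G_\p}W$ with $K_\p$ compact open, they are the cohomology groups of the locally symmetric orbifold of level $K^\p K_\p$ with coefficients in $W'(\epsilon)$.
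They are finitely generated if $W'$ is.
\item On torsion modules they are Pontryagin dual to group homology.
Hence they are compact and turn direct limits into inverse limits.
\item If $V$ is a unitary Banach representation with unit ball $V^0$, then $\HH^d(V)=\HH^d(V/V^0)[1/p]$, because $\p$-arithmetic groups are of type (VFL).
\end{itemize}

Finally we recall the definition of the $\LI$-invariants.
For $\xi\in\Hom_{\cont}(T,\Omega)$ let $\tau_\xi$ be the representation $\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$ of $T$.
Unnormalized induction, continuous or locally analytic, gives exact sequences
\begin{equation}\label{ext}
0\too\Ind_B^{?}\Omega\too\Ind_B^{?}\tau_\xi\too\Ind_B^{?}\Omega\too0,\qquad ?\in\{\cont,\an\}.
\end{equation}
For $i\in\Delta$ let $P_i\supseteq B$ be the corresponding parabolic subgroup of semi-simple rank one and $v_i$ the generalized Steinberg quotient of the smooth induction $\Ind^\infty_{P_i}\Omega$.
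Pullback and pushforward of \eqref{ext} give an extension $\mathcal E_i(\xi)$ of $\Ind_{P_i}^\infty\Omega$ by $\St^{\an}$.
It depends linearly on $\xi$, splits if $\xi$ extends to $P_i$, and descends uniquely to an extension of $v_i$ by $\St^{\an}$ (\cite[Lemma 2.13, Theorem 2.15]{Ge}).
By \cite[Proposition 3.11]{Ge} we have $\HH^q(\St^\infty)=\HH^q(\St^{\cont})$.
So the boundary map of this extension yields
$$c_i(\xi)\colon\HH^q(\St^\infty)\too\HH^q(\St^{\an})\too\HH^{q+1}(v_i).$$
By definition, $\LI_i(\pi,\p)^\epsilon$ consists of all $\lambda\in\Hom_{\cont}(F_\p^\times,\Omega)$ such that $c_i(\lambda\circ i)$ vanishes on the $\pi$-isotypic component.
By \cite[Proposition 3.14]{Ge},
\begin{equation}\label{proper}
\ord_\p\notin\LI_i(\pi,\p)^\epsilon.
\end{equation}

\section{Local considerations}\label{Local}
In this section we describe parabolic induction in terms of compact induction.
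This is a local form of Hida's control theorem (cf.~\cite{Hi}).
It takes the place of the Kohlhaase--Schraen resolution used in \cite{GR}.
All induced representations consist of left equivariant functions on $G_\p$, and $G_\p$ acts by right translation.

\subsection{Inverting Hecke operators}
For a smooth $R[T_0]$-module $Q$ put
$$\CC(Q)=\cind_{T_0N}^{G_\p}Q.$$
The functor $\CC$ is exact and commutes with direct limits.
The formula $([t]f)(g)=f(tg)$ defines an action of $T$ on $\CC(Q)$.
It commutes with $G_\p$ and extends the action of $T_0$ through $Q$.

Let $\kappa\colon T\to\Omega^\times$ be a $\Q_p$-algebraic character.
Write $\kappa\circ i^\vee=\prod_\sigma\sigma^{-k_{i,\sigma}}$, where $\sigma$ runs through the embeddings $F_\p\to\Omega$.
We call $\kappa$ a \emph{weight} if all $k_{i,\sigma}\geq0$, and a \emph{regular weight} if all $k_{i,\sigma}>0$.
Let $V_\kappa$ be the irreducible $\Q_p$-algebraic representation of lowest weight $\kappa$.
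Choose a $G(\OO_\p)$-stable lattice $V^0_\kappa$ that is the sum of its weight spaces.

Put $T^+=\{t\in T\mid tN_0t^{-1}\subseteq N_0\}$ and fix $z\in T^+$ with $\ord_\p i(z)>0$ for all $i\in\Delta$.
We consider two kinds of $I_n$-modules $W$, each with an auxiliary action $\star$ of $T^+$:
\begin{enumerate}[(a)]
\item $W=Q$ is a module over $T(\OO_\p/\p^n)$, and $t\star w=w$;
\item $W=V_\kappa/V_\kappa^0$, $n=1$, and $t\star w=\kappa(t)^{-1}tw$. Here we put $Q=(\Omega/R)(\kappa)$.
\end{enumerate}
The monoid $T^+$ acts on $\cind_{B_0}^{G_\p}W$ by
$$(U_tf)(g)=\sum_{u\in tN_0t^{-1}\backslash N_0}u^{-1}\big(t\star f(t^{-1}ug)\big).$$

\begin{Lem}\label{invert}
In both cases the operators $U_t$ preserve $\cind_{I_n}^{G_\p}W$, and there is a $G_\p$-equivariant isomorphism
$$\big(\cind_{I_n}^{G_\p}W\big)[U_z^{-1}]\cong\CC(Q)$$
under which $U_t$ corresponds to $[t]^{-1}$.
\end{Lem}
\begin{proof}
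The space $\cind_{B_0}^{G_\p}W$ is the union of the spaces $\cind_{I_m}^{G_\p}W$ for $m\geq n$.
Let $f$ be $I_m$-equivariant and $m'\geq n$.
Then $g\mapsto t\star f(t^{-1}g)$ is equivariant for $tI_mt^{-1}\cap I_{m'}$.
Suppose that $m'=m$, or that $t=z$ and $m'=m-1$.
By the Iwahori decomposition, the cosets of this group in $I_{m'}$ are represented by $tN_0t^{-1}\backslash N_0$.
Hence $U_tf$ is $I_{m'}$-equivariant.
This proves the first claim.
It also shows that we may replace $I_n$ by $B_0$ after inverting $U_z$.

In case (b) the projection $W\to Q$ to the lowest weight space is compatible with $B_0$ and $\star$.
On its kernel $z\star$ is divisible by a uniformizer of $R$, so $U_z$ is locally nilpotent on the induction of the kernel.
We may therefore replace $W$ by $Q$.

The map $f\mapsto\sum_{u\in N_0\backslash N}f(u\,\cdot)$ from $\cind_{B_0}^{G_\p}Q$ to $\CC(Q)$ transforms $U_t$ into $[t]^{-1}$.
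Put $N_j=z^{-j}N_0z^j$.
Left translation by $z^j$ in the $j$-th term identifies the direct system defined by $U_z$ with the system $\cind_{T_0N_j}^{G_\p}Q$, with summation as transition maps.
Choose a continuous section of $G_\p\to Y=T_0N\backslash G_\p$.
The system becomes $\Z[N_j\backslash N]\otimes C_c^\infty(Y,Q)$.
Since $N=\bigcup N_j$, its limit is $C^\infty_c(Y,Q)=\CC(Q)$.
\end{proof}

\subsection{Principal series}
Let $t_1,\dots,t_r\in T$ represent a basis of $T/T_0$.

\begin{Lem}\label{koszul}
Let $\tau$ be a smooth $R[T]$-module.
The Koszul complex of the operators $[t_j]-\tau(t_j)$ on $\CC(\tau)$ is a resolution of $\Ind_B^\infty\tau$, functorially in $\tau$.
\end{Lem}
\begin{proof}
The operators $\tau(t)[t]^{-1}$ define an action of $T/T_0$ on $\CC(\tau)$.
By the Iwasawa decomposition, $G_\p$ is the disjoint union of the open sets $tNG(\OO_\p)$ for $t\in T/T_0$.
So $\CC(\tau)=\Z[T/T_0]\otimes\CC_1$, where $\CC_1$ consists of the functions supported on $NG(\OO_\p)$.
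Summation over $T/T_0$ is $G_\p$-equivariant and maps $\CC_1$ isomorphically onto $\Ind_B^\infty\tau$.
\end{proof}

Combining the two lemmas, we get for every unramified character $\theta\colon T\to\Qpb^\times$
\begin{equation}\label{ps}
\big(\cind_I^{G_\p}\Qpb\big)\big/\big(U_t-\theta(t)^{-1}\mid t\in T^+\big)\cong\Ind_B^\infty\theta.
\end{equation}
In particular, all $U_t$ act trivially on the line $\Hom_{G_\p}(\cind_I^{G_\p}\Omega,\St^\infty)$.

\begin{Lem}\label{regular}
Let $\kappa$ be a regular weight and $\chi\colon T\to\overline{\Z}_p^\times$ a character that agrees with $\kappa$ on $T_0$.
Then $\Ind_B^\infty(\chi\kappa^{-1})$ is irreducible, and the $U_t$ act semi-simply on its $I$-invariants.
\end{Lem}
\begin{proof}
The representation is the normalized induction of $\theta=\chi\kappa^{-1}\delta_B^{-1/2}$.
Let $\varpi$ be a uniformizer of $F_\p$.
For every positive root $\alpha$ the $p$-adic valuation of $\theta(\alpha^\vee(\varpi))$ is larger than that of $\#(\OO_\p/\p)$.
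So the Weyl conjugates of $\theta$ are distinct and $\theta\circ\alpha^\vee\neq|\cdot|^{\pm1}$.
Both claims now follow from the description of the Iwahori invariants as a Jacquet module and the irreducibility criterion for regular characters (see \cite{Cas}).
\end{proof}

\section{Hida families}\label{Families}
We deform the whole $\pi$-isotypic component of cohomology along a line in weight space.
No Galois representations are used in this section.

\subsection{The $\pi$-isotypic component}
Abbreviate $\HH^d=\HH^d(\cind_I^{G_\p}\Omega)$, and similarly with compact support.
These spaces have finitely many simple subquotients as modules over the Hecke algebra of level $K^\p$.
We choose an element $h$ of that algebra that acts as the identity on $(\pi^{\p,\infty})^{K^\p}$ and as zero on the other simple subquotients.
It commutes with $\T$.
A subscript $\pi$ denotes the generalized eigenspace of $h$ for the eigenvalue $1$.
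This is an exact functor on finite-dimensional spaces.

\begin{Lem}\label{isotypic}
\begin{enumerate}[(a)]
\item The map $\HH^d_{c,\pi}\to\HH^d_\pi$ is an isomorphism, and these spaces are non-zero exactly for $d=q$.
On $\HH^q_\pi$ the algebra $\T$ acts through $\varphi$, and all $U_t$ act trivially.
\item Let $V$ be a smooth representation of finite length whose constituents have Iwahori-fixed vectors and are different from $\St^\infty$.
Then $\HH^q(V)_\pi=0$.
\end{enumerate}
\end{Lem}
\begin{proof}
By Franke's theorem \cite{Fr} and (SMO), the space $\HH^\ast_\pi$ lies in the cuspidal cohomology, which is semi-simple.
It comes from representations that are Steinberg at $\p$ and tempered at infinity.
This gives the statements on $\HH^d_\pi$ (cf.~\cite[Proposition 3.6]{Ge}).
Cuspidal classes lift to cohomology with compact support.
After summing over all $\epsilon$, Poincar\'e duality and complex conjugation show that $\HH^d_{c,\pi}$ and $\HH^{2q-d}_\pi$ have the same dimension.
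This proves (a).

For (b), resolve $V$ by finite direct sums $P$ of copies of $\cind_I^{G_\p}\Omega$.
This is possible since the Iwahori--Hecke algebra is Noetherian.
By (a) the space $\HH^d(P)_\pi$ vanishes for $d\neq q$, and it is functorially a sum of copies of $\Hom_{G_\p}(P,\St^\infty)$ for $d=q$.
Hence $\HH^q(V)_\pi$ is a sum of copies of $\Hom_{G_\p}(V,\St^\infty)=0$.
\end{proof}

\subsection{One-parameter families}
For a smooth torsion $R[T_0]$-module $Q$ put $\HH^d_{\ord}(Q)=\HH^d(\CC(Q))$.
It carries the operators $[t]$.
For a finite-dimensional representation $\tau$ of $T_0$ over $\Omega$ with stable lattice $\tau^0$ put $\HH^d_{\ord}(\tau)=\HH^d_{\ord}(\tau/\tau^0)[1/p]$.
This is independent of $\tau^0$.

By Lemma \ref{invert} the module $\HH^d_{\ord}((\Omega/R)(\kappa))$ is the ordinary part, with respect to $U_z$, of the cohomology of level $K^\p I$ with coefficients in the dual of $V_\kappa^0$.
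In particular, it is finitely generated over $R$.
The same holds with compact support.

Via $\Qpb\cong\C$ we regard $V_\kappa$ as a representation of $G_\infty$.
It is trivial at those infinite places that do not induce $\p$.

\begin{Def}
An \emph{ordinary pair} $(\Pi,\chi)$ of regular weight $\kappa$ consists of a discrete automorphic representation $\Pi$ of $G$ that has cohomology with coefficients in $V_\kappa'$, and a character $\chi\colon T\to\overline{\Z}_p^\times$ with $\chi|_{T_0}=\kappa$, such that $\Pi_\p\cong\Ind_B^\infty(\chi\kappa^{-1})$.
\end{Def}

Fix a regular weight $\kappa$ with $\kappa(T_0)\subseteq1+p^2R$.
Every regular weight has a power with this property.
Let $T_0$ act on $\Lambda=R[[X]]$ through $t\mapsto\exp(X\log\kappa(t))$, and put $Q=\Hom_{R,\cont}(\Lambda,\Omega/R)$.
Then $Q[X-k]=(\Omega/R)(\kappa^k)$ for $k\in p\Z$.

\begin{Pro}\label{family}
For $\nu$ large enough and $\OO=\Omega\langle X/p^\nu\rangle$ there is a direct summand $M$ of $\HH^q_{\ord}(Q)\otimes_\Lambda\OO$, stable under $\T$ and $T$, with the following properties.
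\begin{enumerate}[(a)]
\item $M$ is free of finite positive rank over $\OO$.
For $j\geq1$ the space $\HH^d_{\ord}(Q[X^j])[1/p]_\pi$ is $M/X^jM$ if $d=q$, and zero otherwise.
\item Put $M_k=M/(X-k)M$.
On $M_0$ the algebra $\T$ acts through $\varphi$ and $T$ acts trivially.
\item For positive $k\in p^\nu\Z$ the space $M_k\otimes\Qpb$ has a basis of simultaneous eigenvectors for $\T$ and $T$.
For each of them there is an ordinary pair $(\Pi,\chi)$ of weight $\kappa^k$ with $\Pi^{K^\p}\neq0$, such that $\T$ acts as on $\Pi$ and $T$ acts through $\chi$.
\end{enumerate}
\end{Pro}
\begin{proof}
Every non-zero $a\in\Lambda$ is surjective on $Q$.
This gives exact sequences
\begin{equation}\label{control}
0\too\HH^d_{\ord}(Q)/a\too\HH^d_{\ord}(Q[a])\too\HH^{d+1}_{\ord}(Q)[a]\too0.
\end{equation}
Taking $a=X$ and applying Nakayama's lemma, we see that the compact $\Lambda$-modules $\HH^d_{\ord}(Q)$ are finitely generated.
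The ring of germs of analytic functions at $X=0$ is a Henselian discrete valuation ring.
After base change to it, $\HH^d_{\ord}(Q)$ therefore has a unique direct summand $M^d$, cut out by a polynomial in $h$, that lifts the $\pi$-part modulo $X$.

We have $\HH^d_{\ord}(Q[X])[1/p]_\pi=\HH^d_\pi$ by Lemma \ref{isotypic}.
So \eqref{control} shows that $M^d=0$ for $d\neq q$, that $M^q$ has no $X$-torsion, and that $M^q/X=\HH^q_\pi$.
Let $M$ be the extension of $M^q$ to a small disc.
Then (a) and (b) follow from \eqref{control} and Lemma \ref{isotypic}.

The same construction with compact support gives a map $M_c\to M$.
It is bijective modulo $X$, hence bijective for large $\nu$.
By \eqref{control} with $a=X-k$, the space $M_k$ thus embeds into the interior cohomology with coefficients in $V'_{\kappa^k}$.
Interior cohomology is a subquotient of the cohomology of the discrete spectrum (see \cite{BoGa}).
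So over $\Qpb$ it is a direct sum of Hecke modules $(\Pi^\infty)^{K^\p I}$ with $\Pi$ discrete.
The algebra $\T$ acts on each of them by scalars.

Suppose that a character $\chi$ of $T$ occurs both in $M_k$ and in such a summand.
It is unitary, because $T$ acts on the compact module $\HH^q_{\ord}(Q)$, and it agrees with $\kappa^k$ on $T_0$.
Under $\cind_I^{G_\p}V_{\kappa^k}\cong(\cind_I^{G_\p}\Omega)\otimes V_{\kappa^k}$ the operator $U_t$ corresponds to $\kappa(t)^{-k}U_t\otimes1$.
By \eqref{ps}, $\Pi_\p$ is therefore a quotient of $\Ind_B^\infty(\chi\kappa^{-k})$.
Now (c) follows from Lemma \ref{regular}.
\end{proof}

Fix a basis of $M$.
The operators in $\T$ and $T$ lie in the finitely generated $\Lambda$-module $\End_\Lambda(\HH^q_{\ord}(Q))$, so their matrices over $\OO$ form a bounded set.
Hence, as $k$ tends to $0$ in $\Z_p$, we have
\begin{equation}\label{taylor}
a|_{M_k}=\varphi(a)+O(|k|_p),\qquad [t]|_{M_k}=1+k\,\xi_\kappa(t)+O(|k|_p^2),
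\end{equation}
uniformly in $a\in\T$ and $t\in T$.
Here
$$\xi_\kappa\colon T\too\End_\Omega(M_0)$$
is a continuous homomorphism whose restriction to $T_0$ is the scalar $\log\kappa$.

\subsection{Derivatives and $\LI$-invariants}
The following is a variant of the main result of \cite{GR}.

\begin{Pro}\label{derivative}
If $\xi_\kappa$ takes values in the scalars, then $\xi_\kappa\circ i^\vee\in\LI_i(\pi,\p)^\epsilon$ for all $i\in\Delta$.
\end{Pro}
\begin{proof}
Put $\xi=\xi_\kappa$.
Let $\tau$ be a finite-dimensional representation of $T$ with a stable lattice $\tau^0$.
Lemma \ref{koszul}, applied to $\tau/\tau^0$, gives a functorial spectral sequence
$$\HH^a\big(T/T_0,\HH^b_{\ord}(\tau)\big)\Longrightarrow\HH^{a+b}(\Ind_B^{\cont}\tau),$$
where $t$ acts by $\tau(t)[t]^{-1}$.
We apply it to $\Omega\subseteq\tau_\xi$.
We may identify $\tau_\xi$ with the dual of $\Omega[X]/X^2$, with $t$ acting by $1+\xi(t)X$.
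By Proposition \ref{family} the $\pi$-parts of both spectral sequences are concentrated in the row $b=q$, where the coefficients are $M/X^2M$ and $M/XM$ respectively.
By assumption $T/T_0$ acts trivially on them.
So
$$\HH^q(\Ind_B^{\cont}\tau_\xi)_\pi=M/X^2M\too M/XM=\HH^q(\Ind_B^{\cont}\Omega)_\pi$$
is surjective.
In other words, the boundary map of the continuous sequence \eqref{ext} vanishes on $\HH^q(\Ind_B^{\cont}\Omega)_\pi$.

Let $x\in\HH^q(\St^{\cont})_\pi$.
By functoriality of boundary maps, the image of $c_i(\xi)(x)$ in $\HH^{q+1}(\Ind_{P_i}^\infty\Omega)$ is obtained by pulling $x$ back to $\Ind_B^{\cont}\Omega$, applying that boundary map and restricting.
Thus it is zero.
Lemma \ref{isotypic}(b), applied to the kernel of $\Ind_{P_i}^\infty\Omega\to v_i$, shows that $\HH^{q+1}(v_i)_\pi$ injects into $\HH^{q+1}(\Ind_{P_i}^\infty\Omega)_\pi$.
Hence $c_i(\xi)(x)=0$.

Finally put $\lambda=\frac12\xi\circ i^\vee$.
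Then $\xi-\lambda\circ i$ is trivial on the image of $i^\vee$, so it extends to $P_i$.
Therefore $c_i(\lambda\circ i)=c_i(\xi)$.
\end{proof}

\section{Homomorphisms to the dual group}\label{Dual}
Let $\Gd$ be the adjoint quotient of the dual group of $G$, regarded as a split group over $\Omega$ and as a subgroup of $GL(\gd)$, where $\gd$ is its Lie algebra.
Let $\Td\subseteq\Bd$ be its standard torus and Borel subgroup.
The simple roots are the $i^\vee$, $i\in\Delta$.
A \emph{class function} is a regular function on $\Gd$ that is invariant under conjugation.
We show that class functions control the homomorphisms of interest to us, both pointwise and analytically.

\subsection{Rigidity}
A homomorphism $\rho\colon\Gamma\to\Gd(\Qpb)$ is \emph{semi-simple} if the Zariski closure $\GG$ of its image is reductive.
We call it \emph{principal} if, moreover, $\GG$ contains a regular unipotent element of $\Gd$.

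Let $\rho$ be principal.
By the Jacobson--Morozov theorem $\GG^\circ$ contains a principal $PGL_2$ of $\Gd$.
We use the basic properties of these subgroups from \cite{Ko}.
After conjugation its diagonal torus $D$ has centralizer $\Td$.
The centralizer of the principal $PGL_2$ is trivial.
Hence $\GG^\circ$ is semi-simple with trivial centralizer, and $T_\GG=\Td\cap\GG^\circ$ is a maximal torus of $\GG^\circ$.

A statement close to the next lemma is used by Kret and Shin \cite{KS}.

\begin{Lem}\label{unique}
Let $\rho,\rho'\colon\Gamma\to\Gd(\Qpb)$ be homomorphisms with $f\circ\rho=f\circ\rho'$ for all class functions $f$.
If $\rho$ is principal, then $\rho$ and $\rho'$ are conjugate.
\end{Lem}
\begin{proof}
First let $\rho'$ be semi-simple.
The two representations on $\gd$ are semi-simple with the same character, hence isomorphic.
So $\rho'=j\circ\rho$ for an embedding $j\colon\GG\to\Gd$ given by conjugation in $GL(\gd)$.
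By density $j$ preserves all class functions.
A $PGL_2$ is principal if and only if $\gd$ has $\rk\Gd$ irreducible summands under it, and all principal embeddings are conjugate.
We may therefore assume that $j$ is the identity on the principal $PGL_2$.

Then $j(T_\GG)\subseteq\Td$, and $j(t)$ is a Weyl conjugate of $t$ for each $t\in T_\GG$.
As $T_\GG$ is irreducible, a single element of the Weyl group works for all $t$.
It fixes $D$ pointwise, so it is trivial.
The weights of $\mathfrak{sl}_2$ on $\mathrm{Lie}\,\GG$ are even, and the zero weight space is $\mathrm{Lie}\,T_\GG$.
So our $PGL_2$ is also principal in $\GG^\circ$.
Together with $T_\GG$ it generates all simple root groups and their opposites.
Thus $j$ is the identity on $\GG^\circ$.
For $g\in\GG$ the element $g^{-1}j(g)$ now centralizes $\GG^\circ$, so it is trivial.

If $\rho'$ were not semi-simple, its semi-simplification would lie in a proper Levi subgroup and be conjugate to $\rho$.
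This is impossible because $\rho$ has trivial centralizer.
\end{proof}

The proof of the infinitesimal version is modelled on the use of enormous images in the Taylor--Wiles method (cf.~\cite{NT}).

\begin{Lem}\label{infinitesimal}
Let $\Gamma$ be profinite and $\rho\colon\Gamma\to\Gd(\Omega)$ continuous and principal.
Let $c\colon\Gamma\to\gd$ be a continuous cocycle such that all class functions take the same values on $(1+\varepsilon c)\rho\colon\Gamma\to\Gd(\Omega[\varepsilon]/\varepsilon^2)$ as on $\rho$.
Then $c$ is a coboundary.
\end{Lem}
\begin{proof}
The torus $D$ contains strongly regular semi-simple elements of $\Gd$, and this is an open condition.
So there is $g\in\Gamma$ such that $\rho(g)$ lies in $\GG^\circ$ and is strongly regular.
At such a point the differentials of the class functions cut out the tangent space of the conjugacy class.
For $g'\in\ker\rho$ both $c(g)$ and $c(g'g)=c(g')+c(g)$ thus lie in $(1-\Ad\rho(g))\gd$.
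Hence $\rho(g)$ has no non-zero fixed vector in the $\Qpb$-span $U$ of $c(\ker\rho)$.

The space $U$ is stable under $\GG$.
If it is non-zero, then so is $U^D$, because every non-zero representation of $PGL_2$ has the weight zero.
But $U^D\subseteq\mathrm{Lie}\,\Td$ is fixed by $T_\GG$, and $\rho(g)$ is conjugate in $\GG^\circ$ to an element of $T_\GG$.
So $U=0$, and $c$ factors through the compact $p$-adic Lie group $\rho(\Gamma)$.

The radical of the Lie algebra of $\rho(\Gamma)$ spans a solvable ideal of $\mathrm{Lie}\,\GG$, so it is zero.
By Whitehead's lemma and Lazard's comparison theorem \cite{La} we get $\HH^1(\rho(\Gamma),\gd)=0$.
\end{proof}

\subsection{Analytic coordinates}
Let $\Gamma$ be the Galois group of the maximal extension of a number field that is unramified outside a finite set, and let $\mathcal F\subseteq\Gamma$ be a dense subset.
The use of a slice in the following proof is familiar from the theory of pseudocharacters (cf.~\cite{BHKT}).
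The difference is that only class functions in one variable are given.

\begin{Pro}\label{coordinates}
Let $\rho\colon\Gamma\to\Gd(\Omega)$ be continuous and principal, and let $\gamma_0\in\Gamma$ be such that $\rho(\gamma_0)$ is a regular element of $\Td$.
Let $\rho_y\colon\Gamma\to\Gd(\Qpb)$ be a sequence of continuous homomorphisms with $f\circ\rho_y\to f\circ\rho$ uniformly for every class function $f$.
After conjugating the $\rho_y$ and discarding finitely many, the following hold.
\begin{enumerate}[(a)]
\item $\rho_y\to\rho$ uniformly, and $\rho_y(\gamma_0)\in\Td$.
\item There are class functions $f_1,\dots,f_m$, elements $g_1,\dots,g_m\in\mathcal F$ and a closed polydisc $\mathbb D$ over $\Omega$ around $0$ with the following property.
Put
$$u(y)=\big(f_j(\rho_y(g_j))-f_j(\rho(g_j))\big)_{1\leq j\leq m}.$$
For each regular function $b$ on $\Gd$ there is a bounded family $(\Phi_g)_{g\in\Gamma}$ of analytic functions on $\mathbb D$ with
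$$\Phi_g(0)=b(\rho(g))\quad\text{and}\quad\Phi_g(u(y))=b(\rho_y(g))\quad\text{for all }g\text{ and }y.$$
\end{enumerate}
\end{Pro}
\begin{proof}
For almost all $y$ the characteristic polynomials of $\rho_y$ and $\rho$ on $\gd$ are congruent.
So their semi-simplified reductions have the same open kernel, and the images of this kernel are pro-$p$ groups.
Its maximal pro-$p$ quotient is topologically finitely generated.
We may therefore replace $\Gamma$ by a quotient with finitely many topological generators $\gamma_0,\dots,\gamma_s$.

Let $x,x_y\in\Gd^{s+1}$ be the tuples of images of the generators, and $\bar x,\bar x_y$ their images in the affine quotient $Z=\Gd^{s+1}/\!/\Gd$.
Let $A\subseteq\Omega[Z]$ be the subalgebra generated by class functions evaluated on words.
It contains the traces of all words on $\gd$.
By theorems of Procesi \cite{Pr} and Vinberg \cite{Vi}, $\Omega[Z]$ is therefore finite over $A$.
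By Lemma \ref{unique}, applied to a free group, $\bar x$ is the only point of $Z$ above the corresponding maximal ideal $\mathfrak a\subseteq A$.
So every function vanishing at $\bar x$ has a power in $\mathfrak a\,\Omega[Z]$.
Along the sequence $\bar x_y$ the elements of $\mathfrak a$ tend to zero, and those of $\Omega[Z]$ stay bounded by integrality.
Hence $\bar x_y\to\bar x$.

The orbit of $x$ is closed (see \cite{Ri}) and its stabilizer is trivial.
By Luna's slice theorem \cite{Lu}, the map $\Gd^{s+1}\to Z$ is a $\Gd$-torsor over a Zariski neighbourhood of $\bar x$.
As $\rho(\gamma_0)$ is regular, $\Td\times\Gd^s$ is transversal to the orbit.
So it contains a smooth locally closed subvariety $Y$ through $x$ such that $Y\to Z$ is \'etale at $x$.
By the inverse function theorem we can conjugate $\rho_y$ so that $x_y\in Y$ and $x_y\to x$.
Fix a $\rho$-stable lattice in $\gd$.
A congruence between $\rho_y$ and $\rho$ on the generators holds on all of $\Gamma$.
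This proves (a).

Let $\mathcal R$ be the universal lifting ring of the reduction of $\rho$, as a linear representation on this lattice.
Let $\mathfrak Y$ be the subspace of its rigid generic fibre on which the tuple of generators lies in $Y$.
The $\rho_y$ are points of $\mathfrak Y$ converging to $\rho$.
A tangent vector of $\mathfrak Y$ at $\rho$ is a continuous lift of $\rho$ to $\Gd(\Omega[\varepsilon]/\varepsilon^2)$.
Suppose that it is killed by the functions $\rho'\mapsto f(\rho'(g))$ for all class functions $f$ and all $g\in\mathcal F$.
By density and Lemma \ref{infinitesimal} it is tangent to the orbit of $x$.
It is also tangent to $Y$, so it is zero.

Hence finitely many of these functions, normalized to vanish at $\rho$, generate the maximal ideal of the local ring of $\mathfrak Y$ at $\rho$.
They define a closed immersion $u$ of an affinoid neighbourhood $\mathfrak U$ of $\rho$ into a polydisc $\mathbb D$.
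Given $b$, extend it to a regular function on $GL(\gd)$.
The functions $\rho'\mapsto b(\rho'(g))$ then lie in $p^{-e}\mathcal R$ for some $e$ independent of $g$.
So they are bounded in $\OO(\mathfrak U)$.
By the open mapping theorem they have bounded lifts $\Phi_g$ to $\OO(\mathbb D)$.
\end{proof}

\section{Galois representations}\label{Galois}
\subsection{The reciprocity hypothesis}\label{Reciprocity}
Let $E/F$ be the smallest Galois extension over which $G$ is an inner form of a split group.
The prime $\p$ splits completely in $E$.
We fix an embedding of $\overline F$ into an algebraic closure of $F_\p$.
It gives an inclusion $\Gal_{F_\p}\subseteq\Gal_E$ and identifies $\Delta$ with the set of absolute simple roots of $G$.

A homomorphism $\rho_\p\colon\Gal_{F_\p}\to\Gd(\Omega)$ is \emph{special} if, up to conjugation, it takes values in $\Bd$ and $i^\vee\circ\rho_\p=\omega$ for all $i\in\Delta$.
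The root $i^\vee$ gives a quotient map
$$\begin{pmatrix}i^\vee&b_i\\0&1\end{pmatrix}\colon\Bd\too\begin{pmatrix}\ast&\ast\\0&1\end{pmatrix}.$$
If $\rho_\p$ is special, then $b_i\circ\rho_\p$ is a cocycle with values in $\Omega(1)$.
Its annihilator under the cup product is the \emph{Fontaine--Mazur $\LI$-invariant} $\LI_i(\rho_\p)\subseteq\Hom_{\cont}(F_\p^\times,\Omega)$.

\begin{Hyp}[R]
Let $\Pi$ be either $\pi$ or a member of an ordinary pair.
There is a continuous semi-simple homomorphism $\rho_\Pi\colon\Gal_E\to\Gd(\Qpb)$, whose restriction to $\Gal_{F_\p}$ we call $\rho_{\Pi,\p}$, with the following properties.
\begin{enumerate}[(R1)]
\item Let $v\nmid p$ be a finite place at which $G$ and $\Pi$ are unramified.
Then $\rho_\Pi$ is unramified at all $w\mid v$.
If $v$ splits completely in $E$, the semi-simple part of $\rho_\Pi(\mathrm{Frob}_w)$ is the image of the Satake parameter of $\Pi_v$.
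\item If $(\Pi,\chi)$ is an ordinary pair, then a conjugate of $\rho_{\Pi,\p}$ takes values in $\Bd$ and satisfies $i^\vee\circ\rho_{\Pi,\p}=(\chi\circ i^\vee)\,\omega$ for all $i\in\Delta$.
\item The Zariski closure of the image of $\rho_{\pi,\p}$ contains a regular unipotent element.
\end{enumerate}
\end{Hyp}

\begin{Rem}\label{usual}
\begin{enumerate}[(i)]
\item Conditions (R2) and (R3) are consequences of the usual local-global compatibility at $\p$.
For $\pi$ it predicts a regular nilpotent monodromy operator.
By Tannakian formalism this operator lies, after extension of scalars, in the Lie algebra of the Zariski closure of the image.
For an ordinary pair it predicts that $\rho_{\Pi,\p}$ is crystalline, with the same Frobenius class and Hodge--Tate cocharacters as the homomorphism to $\Td$ described in (R2).
In each irreducible representation of $\Gd$ the Frobenius eigenline of the highest weight is then weakly admissible.
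The resulting Galois stable lines are compatible with tensor products and define the Borel subgroup.
\item The conjecture in \cite{Ge} concerns any homomorphism to the $C$-group attached to $\pi$ as in \cite{BuGe}.
Being special and the invariants $\LI_i$ depend only on its projection $\Gal_E\to\Gd$.
By (R3) the homomorphism $\rho_\pi$ is principal, so Chebotarev's theorem and Lemma \ref{unique} show that this projection is conjugate to $\rho_\pi$.
Theorem \ref{main} therefore applies to every such homomorphism.
If Satake parameters are matched with geometric Frobenius elements instead, one has to replace $i$ by its image under the opposition involution on one side of the equality.
\end{enumerate}
\end{Rem}

\subsection{Equality of $\LI$-invariants}
\begin{Thm}\label{main}
Assume Hypothesis {\rm (R)}.
Then $\rho_{\pi,\p}$ is special, and
$$\LI_i(\pi,\p)^\epsilon=\LI_i(\rho_{\pi,\p})$$
for all $i\in\Delta$ and all sign characters $\epsilon$.
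This subspace has codimension one.
\end{Thm}
\begin{proof}
We may assume that $\rho_\pi$ takes values in $\Gd(\Omega)$.
Fix $\epsilon$ and $\kappa$, and let $M$ be as in Proposition \ref{family}.
Let $k$ run through the large powers of $p$, and let $y$ run through the systems of eigenvalues of $\T$ and $T$ on the spaces $M_k\otimes\Qpb$.
For each $y$ choose a corresponding ordinary pair $(\Pi_y,\chi_y)$ and put $\rho_y=\rho_{\Pi_y}$.

\emph{Step 1: convergence.}
Let $\Gamma$ be the Galois group of the maximal extension of $E$ unramified outside $S$.
Let $\mathcal F\subseteq\Gamma$ be the dense set of Frobenius elements at places that are split over $F$.
Let $f$ be a class function defined over $\Z$ and $g\in\mathcal F$.
By (R1) and the integral Satake isomorphism there is an element $a_{f,g}\in\T$ with eigenvalue $f(\rho_y(g))$ on $\Pi_y$ and $f(\rho_\pi(g))$ on $\pi$.
By \eqref{taylor} we conclude that $f\circ\rho_y\to f\circ\rho_\pi$ uniformly.
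Likewise $\chi_y\to1$ uniformly.

Choose $\gamma_0\in\Gal_{F_\p}$ such that $\omega(\gamma_0)$ has infinite order.
Define $t_0\in\Td$ by $i^\vee(t_0)=\omega(\gamma_0)$ for all $i$.
It is regular and has trivial stabilizer in the Weyl group.
By (R2), $\rho_y(\gamma_0)$ has the same class functions as an element $t_y\in\Td$ with $t_y\to t_0$.
So $\rho_\pi(\gamma_0)$ is conjugate to $t_0$, and we may assume that they are equal.
We now normalize the $\rho_y$ as in Proposition \ref{coordinates}.

For almost all $y$ the element $t_y$ is regular.
So we can choose the conjugate in (R2) to send $\gamma_0$ to $t_y$.
Both $t_y$ and $\rho_y(\gamma_0)$ lie in $\Td$ and are close to $t_0$.
An element conjugating one into the other therefore lies in $\Td$.
Thus the restriction of $\rho_y$ itself to $\Gal_{F_\p}$ has the form described in (R2).
Passing to the limit, we see that $\rho_{\pi,\p}$ is special.

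The cocycle $\beta=b_i\circ\rho_{\pi,\p}$ is not a coboundary.
Otherwise the image of $\rho_{\pi,\p}$ under $(i^\vee,b_i)$ would lie in a torus, contradicting (R3).
By local Tate duality, $\LI_i(\rho_{\pi,\p})$ has codimension one.

\emph{Step 2: a cocycle of matrices.}
Fix $i\in\Delta$ and extend $b_i$ to a regular function on $\Gd$.
For $g\in\Gal_{F_\p}$ define operators $\alpha_k(g)$ and $\beta_k(g)$ on $M_k\otimes\Qpb$ by letting them act on the $y$-eigenspace by
$$(\chi_y\circ i^\vee)(g)\qquad\text{and}\qquad b_i(\rho_y(g)).$$
This makes sense by Proposition \ref{family}(c).
We regard them as matrices using the basis of $M$.
They are continuous in $g$ and satisfy
\begin{equation}\label{cocycle}
\beta_k(gg')=\beta_k(g)+\omega(g)\alpha_k(g)\beta_k(g').
\end{equation}
If $g$ corresponds to $x\in F_\p^\times$, then $\alpha_k(g)=[i^\vee(x)]$.
So \eqref{taylor} shows that
$$(\alpha_k-1)/k\too\xi_\kappa\circ i^\vee\quad\text{uniformly on }\Gal_{F_\p}.$$

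Apply Proposition \ref{coordinates}(b) to $b_i$.
The $j$-th coordinate of $u(y)$ is the eigenvalue of an element $u_j\in\T[1/p]$ with $\varphi(u_j)=0$.
By \eqref{taylor} the commuting matrices $u_j|_{M_k}$ tend to zero.
So for almost all $k$ they can be substituted into all the series $\Phi_g$.
Comparing both sides on each eigenspace, we get
$$\beta_k(g)=\Phi_g(u_1|_{M_k},\dots,u_m|_{M_k}).$$
In particular, $\beta_k(g)$ has entries in $\Omega$.
The $\Phi_g$ are uniformly bounded, so $\beta_k$ converges uniformly to the \emph{scalar} function $\beta$.

Let $d$ be the differential on continuous cochains with values in $\Omega(1)$.
By \eqref{cocycle},
$$-\frac1k\,(d\beta_k)(g,g')=\frac{\alpha_k(g)-1}{k}\,\omega(g)\beta_k(g').$$
The right hand side converges uniformly to the matrix of cocycles $(\xi_\kappa\circ i^\vee)\cup\beta$.
A uniform limit of coboundaries is a coboundary, because cocycles with values in $R(1)$ have classes in the lattice $\HH^2(\Gal_{F_\p},R(1))\cong R$.
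We conclude:
\begin{equation}\label{entries}
\text{every matrix entry of }\xi_\kappa\circ i^\vee\text{ lies in }\LI_i(\rho_{\pi,\p}).
\end{equation}

\emph{Step 3: varying the weight.}
On $\OO_\p^\times$ the homomorphism $\xi_\kappa\circ i^\vee$ is the scalar $-\sum_\sigma k_{i,\sigma}\,\sigma\circ\log$.
As $\kappa$ varies, these scalars span $\Hom_{\cont}(\OO_\p^\times,\Omega)$.
By \eqref{entries} the restriction map
$$\LI_i(\rho_{\pi,\p})\too\Hom_{\cont}(\OO_\p^\times,\Omega)$$
is therefore surjective.
Both sides have dimension $[F_\p:\Q_p]$, so it is bijective.
Using \eqref{entries} again, we see that $\xi_\kappa\circ i^\vee$ is scalar on all of $F_\p^\times$, and that these homomorphisms span $\LI_i(\rho_{\pi,\p})$.

The images of the simple coroots generate a subgroup of finite index in $T$.
So $\xi_\kappa$ is scalar, and Proposition \ref{derivative} gives $\LI_i(\rho_{\pi,\p})\subseteq\LI_i(\pi,\p)^\epsilon$.
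The first space is a hyperplane and the second is a proper subspace by \eqref{proper}.
Hence they are equal.
\end{proof}

\subsection{Classical groups}
Let $G'$ be one of the groups listed in Theorem A and $G'\to G$ the quotient map.
In the unitary case we may assume that the hermitian space has dimension at least three, since forms of $PGL_2$ are special orthogonal groups.
Then $E$ is the CM field in the unitary case, and $E=F$ otherwise.
The dual group of $G'$ is $SO_n$ with $n$ odd, $Sp_n$ with $n$ even, or $GL_n$, and $\Gd$ is its image in $PGL_n$.
In each case the weights $e_1,\dots,e_n$ of the standard representation form a chain: the differences $e_j-e_{j+1}$ are simple roots, and every simple root occurs.
We need two known results.

\emph{Transfer.}
A discrete automorphic representation of $G'$ has a parameter $\boxplus_j\,\Sigma_j[d_j]$ of total dimension $n$.
Here the $\Sigma_j$ are self-dual, respectively conjugate self-dual, cuspidal representations of general linear groups over $E$, and $[d]$ is the $d$-dimensional representation of $SL_2$.
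The parameter is compatible with infinitesimal characters and with almost all Satake parameters.
If all $d_j=1$, it is compatible with the local Langlands correspondence at every place.
See \cite{Ar,Mo,KMSW,Is,Ta,Sh}.
The results on which these works were conditional are supplied by \cite{AGIKMS} and \cite{HD}.

\emph{Galois representations.}
A regular algebraic polarizable cuspidal representation of a general linear group over $E$ has a semi-simple, totally odd polarized Galois representation.
It is de Rham above $p$ with the expected Hodge--Tate weights.
At every finite place its Weil--Deligne representation is pure and, after Frobenius semi-simplification, is given by the local Langlands correspondence.
See \cite[Theorem 2.1.1]{BLGGT} and \cite{Car}.

\begin{Thm}\label{classical}
Hypothesis {\rm (R)} holds for the groups of Theorem A.
Hence the conclusion of Theorem \ref{main} holds for them.
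\end{Thm}
\begin{proof}
Let $\Pi$ be $\pi$ or a member of an ordinary pair.
Pull its automorphic forms back to $G'(\A)$ and let $\boxplus_j\Sigma_j[d_j]$ be the parameter of an irreducible constituent.
By the chain property its infinitesimal character is regular for $GL_n$.
So each $\Sigma_j$ is regular algebraic up to a twist by $|\det|^{1/2}$.
We obtain a representation
$$r_\Pi=\bigoplus_j r_j\otimes(1\oplus\omega\oplus\dots\oplus\omega^{d_j-1})$$
of $\Gal_E$ with $r_j$ pure.
We normalize it so that, for almost all $w$, the eigenvalues of $\mathrm{Frob}_w$ are $\mathcal N(w)^{(n-1)/2}$ times the Satake eigenvalues, where $\mathcal N(w)$ is the norm of $w$.

Suppose that all $d_j=1$.
If $E=F$, total oddness means that each $r_j$ preserves a form with multiplier $\omega^{n-1}$, which is symmetric for odd $n$ and alternating for even $n$.
In all cases the projectivization of $r_\Pi$ is thus a homomorphism $\rho_\Pi\colon\Gal_E\to\Gd(\Qpb)$.
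Semi-simple classes in the dual group of $G'$ are determined by their eigenvalues, so (R1) holds.

Let $(\Pi,\chi)$ be an ordinary pair.
At an infinite place inducing $\p$ the entries of the infinitesimal character differ by at least two.
This forces all $d_j=1$.
The pullback of $\Pi_\p$ is an irreducible unramified principal series, by the proof of Lemma \ref{regular}.
So $r_\Pi|_{\Gal_{F_\p}}$ is crystalline, with the same Frobenius eigenvalues and Hodge--Tate weights as the sum of the characters
$$\eta_j=(\chi\circ e_j)\,\omega^{n-j},\qquad 1\leq j\leq n.$$
The Hodge--Tate weights of the $\eta_j$ are strictly monotone in $j$, in the same direction for all embeddings.
So the sum of the first $j$ Frobenius eigenlines is weakly admissible for each $j$.
We get a Galois stable flag with successive quotients $\eta_1,\dots,\eta_n$.
As the $\eta_j$ are distinct, it is the only such flag.
If $E=F$, it is therefore self-dual.
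This proves (R2).

It remains to treat $\pi$.
Take a sequence of ordinary pairs $(\Pi_y,\chi_y)$ from Proposition \ref{family} with $k\to0$.
By \eqref{taylor} and Chebotarev's theorem, $\tr r_{\Pi_y}\to\tr r_\pi$ and $\chi_y\to1$ uniformly.
So the semi-simplification of $r_\pi|_{\Gal_{F_\p}}$ is $1\oplus\omega\oplus\dots\oplus\omega^{n-1}$.
Its Frobenius eigenvalues are the powers of $\mathcal N(\p)$ with exponents $0,\dots,n-1$, each occurring once.

By purity and the Clebsch--Gordan formula, a Jordan block of size $a$ of the monodromy operator of $r_j$ contributes $\min(a,d_j)$ strings of consecutive exponents, each symmetric about $(n-1)/2$.
Any two such strings of integers meet.
So there is one summand $r_1$ and one Jordan block, and $(a,d_1)$ is $(n,1)$ or $(1,n)$.

In the second case, for almost all $v$ split in $E$, the Satake parameter of $\pi_v$ is that of the trivial representation up to the centre.
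Then $\pi_v$ is one-dimensional.
By strong approximation the simply connected cover of $G$ acts trivially on $\pi$, which is absurd since $\pi_\p$ is Steinberg.
So $d_1=1$, and (R1) holds for $\pi$.
Moreover, the monodromy operator has a single Jordan block.
For our groups this means that it is regular, and (R3) follows as in Remark \ref{usual}(i).
\end{proof}

\begin{Cor}\label{inner}
Let $G$ be as in Theorem A.
\begin{enumerate}[(a)]
\item Let $G_1$ be an inner form of $G$ that is also as in Theorem A, and let $\pi_1$ be a representation of $G_1$ as in Section \ref{Setup}.
If $\pi_{1,v}\cong\pi_v$ for almost all $v$, then $\LI_i(\pi_1,\p)^{\epsilon_1}=\LI_i(\pi,\p)^\epsilon$ for all $i$, $\epsilon_1$ and $\epsilon$.
\item Let $A/F$ be an elliptic curve with split multiplicative reduction at $\p$ and Tate period $q_A$.
Suppose that at almost all places split in $E$ the Satake parameter of $\pi$ in $\Gd$ is the image of that of $A$ under the principal homomorphism $PGL_2\to\Gd$.
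Then, for all $i$ and $\epsilon$,
$$\LI_i(\pi,\p)^\epsilon=\{\lambda\in\Hom_{\cont}(F_\p^\times,\Omega)\mid\lambda(q_A)=0\}.$$
\end{enumerate}
\end{Cor}
\begin{proof}
By Lemma \ref{unique}, $\rho_\pi$ is determined by almost all Satake parameters.
This gives (a).
In (b) it shows that $\rho_\pi$ is the composite of the projectivized Tate module of $A$ with the principal homomorphism.
So each $b_i\circ\rho_{\pi,\p}$ represents a non-zero multiple of the Kummer class of $q_A$.
The cup product of this class with $\lambda$ is $\pm\lambda(q_A)$.
\end{proof}

\end{document}
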